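\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,boxedminipage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Rand}{\mathrm{Rand}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\Cov}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{Global Convergence of Hessenberg QR with Local Shifts:\\ Arbitrary Real and Complex Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

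\begin{document}
\maketitle

\begin{abstract}
The classical QR algorithm reads its shifts off the last rows of the current matrix and never takes a step back. Wilkinson proved that one rule of this kind converges on all symmetric matrices. For nonsymmetric matrices the best published guarantee, due to Banks, Garza-Vargas and Srivastava, requires a bound on the eigenvector condition number, complex arithmetic, and trial QR steps that are afterwards discarded.

We remove all three requirements. We give a randomized strategy that sees only the last two rows of the iterates and spends $O(1)$ operations on each shift. In exact arithmetic, on \emph{every} Hessenberg matrix, it produces a subdiagonal entry of relative size $\delta$ within $O(\log^2(1/\delta))$ expected steps. The implied constant is absolute, and the input, which may be defective, is not perturbed. The theorem holds for complex single shifts and also for Francis's double shifts in real arithmetic. On matrices of bounded eigenvector condition number the same strategy takes $O(\log(1/\delta))$ steps.

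The proof has two main ideas. (1) Cauchy's theorem and the Remez inequality give a substitute for the functional calculus in which eigenvectors play no role. It only asks that the resolvent, applied to a few of the vectors generated by the iteration, be polynomially bounded on most of a grid. (2) Whenever this hypothesis fails, one random shift on the grid decouples the matrix with constant probability.
\end{abstract}

\tableofcontents

\section{Introduction}

The shifted QR algorithm of Francis \cite{francis} and Kublanovskaya \cite{kub} is the standard method for the dense nonsymmetric eigenproblem. Starting from an $n\times n$ upper Hessenberg matrix $H_0$, it chooses monic \emph{shift polynomials} $p_t$ of degree $k$ and iterates
\begin{equation}\label{eq:iter}
p_t(H_t)=Q_tR_t,\qquad H_{t+1}=Q_t^*H_tQ_t,\qquad t=0,1,2,\ldots,
\end{equation}
with $Q_t$ unitary and $R_t$ upper triangular.\footnote{If $p_t(H_t)$ is invertible then $H_{t+1}$ is automatically Hessenberg. Otherwise we take any factorization for which it is, such as the one found by the implicit QR algorithm.} We treat the two classical forms of the iteration together:
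\begin{itemize}
\item the \emph{single shift} case $k=1$, in which $H_0$ and $p_t$ are complex;
\item the \emph{real double shift} case $k=2$, in which $H_0$, $p_t$ and $Q_t$ are all real.
\end{itemize}
We always assume $n>k$. A step costs $O(n^2)$ operations in either case \cite{watkins}.

Following \cite{BGS1}, we call $H$ \emph{$\delta$-decoupled} if $|H(i+1,i)|\le\delta\|H\|$ for some $i$, and write $\dec_\delta(H_0)$ for the first $t$ at which $H_t$ is $\delta$-decoupled. At that time the small entry can be set to zero, which splits the problem in two. The aim of the theory is to bound $\dec_\delta(H_0)$ for a rule that chooses the $p_t$ cheaply. Some restriction on the rule is needed if the bound is to say anything about QR, since a rule with access to the whole matrix could find an eigenvalue by another method and hand it over as a shift. The Rayleigh, Wilkinson and Francis shifts all obey the following restriction.

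\begin{definition}[Local Strategy]
A shifting strategy is \emph{local} if it sees only the last two rows of each iterate, stores $O(1)$ numbers between steps, and performs $O(1)$ operations per step.\footnote{Arithmetic is exact. An operation is a field operation, a comparison, a square root, or, for a randomized strategy, a uniform sample from $[0,1]$. Parameters depending only on $\delta$ are computed in advance.}
\end{definition}

In particular, a local strategy cannot try out a shift and then undo it. Its only way of learning about a shift is to apply it, so $\dec_\delta(H_0)$ counts every QR step that is computed.

On Hermitian matrices Wilkinson's local strategy achieves $\dec_\delta(H_0)=O(\log(1/\delta))$ \cite{wilkinson,DT,HP}. Finding a nonsymmetric counterpart has been a central problem about the algorithm since the 1960s; see \cite[Ch.~4]{demmel} and \cite{smale}. In the form closest to Wilkinson's theorem it reads as follows.

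\begin{question}\label{q}
Is there a local strategy under which \eqref{eq:iter} decouples rapidly on every Hessenberg matrix? For real matrices, can it work in real arithmetic?
\end{question}

Banks, Garza-Vargas and Srivastava \cite{BGS1} obtained the first rapid convergence theorem for a large class of nonnormal matrices. Given a bound $B$ on the eigenvector condition number $\kappa_V(H_0)$, their strategy decouples $H_0$ at the cost of
\[
O\big(\log(1/\delta)\cdot\log B\,(\log\log B)^2\big)
\]
single shift steps for large $B$, plus calls to an auxiliary eigenvalue solver. It uses complex shifts and selects them by comparing trial steps. A general input must first be perturbed so that $B$ becomes polynomial in $n/\delta$.

Our main result, Theorem \ref{thm:main}, answers both parts of Question \ref{q} affirmatively with a randomized strategy. Its expected decoupling time is
\[
O\Big(\log(1/\delta)\cdot\min\big\{\log(2\kappa_V(H_0)),\ \log(1/\delta)\big\}\Big)
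\]
on every input, where $\kappa_V=\infty$ for defective matrices. The strategy is given neither $\kappa_V(H_0)$ nor $\|H_0\|$. Thus nonnormality, however severe, costs at most one factor of $\log(1/\delta)$ over the Hermitian bound, in any dimension.

\medskip
\noindent\emph{Motivation and Scope.} Our purpose is to establish what the QR iteration can do when it is run in the classical way. The absolute constants are enormous (Remark \ref{rem:constants}), and we do not propose the strategy as a replacement for those in software. We do not analyze rounding errors. We also do not know whether the exponent $2$ is optimal for local strategies, or whether some deterministic local strategy satisfies the same bound.

\subsection{Statement of Results and Key Ideas}

Throughout, $k\in\{1,2\}$, $\delta\in(0,1/2]$, and $H_0$ is an arbitrary Hessenberg matrix, real if $k=2$. Logarithms are natural, and $C$ denotes an absolute constant. The first theorem concerns the deterministic part of our strategy.

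\begin{theorem}[Deterministic Shifts]\label{thm:det}
There is a deterministic local strategy $\Det_{k,\delta}$ of degree $k$ such that
\begin{equation}\label{eq:detkappa}
\dec_\delta(H_0)\le C\log(2\kappa_V(H_0))\log(1/\delta)
\end{equation}
for every diagonalizable $H_0$, and
\begin{equation}\label{eq:detn}
\dec_\delta(H_0)\le C\,n\log(n/\delta)\log(1/\delta)
\end{equation}
for every $H_0$. When $k=2$, all of its shift polynomials are real.
\end{theorem}

\noindent\emph{Key Ideas.} The bound \eqref{eq:detkappa} serves as a warmup and is proved in Section \ref{sec:warm}. The strategy watches the \emph{pivots} $\tau_t=|R_t(n,n)|$. Take $k=1$, and suppose that $m\gg\log(2\kappa_V)$ consecutive steps with shift $c$ have pivots with geometric mean at most $0.9\rho$. Then the underlying inverse iteration is concentrated on eigenvalues within distance $\rho$ of $c$. We cover that disk by four squares and shift at their centers in turn, until one of them yields smaller pivots.

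Steps spent on a wrong square cannot be undone, and they weaken the eigenvalues we are looking for. But $m$ such steps do so by a factor of only $e^{O(m)}$. We compensate by giving each square a constant factor more time than the preceding one.

\begin{theorem}[Arbitrary Matrices]\label{thm:main}
There is a randomized local strategy $\Rand_{k,\delta}$ of degree $k$, with real shift polynomials when $k=2$, that has the following properties for every $H_0$.
\begin{enumerate}
\item (Rapid Decoupling) For every $\ell\ge1$,
\[
\P\big[\dec_\delta(H_0)>C\ell\log^2(1/\delta)\big]\le e^{-\ell}.
\]
In particular, $\E[\dec_\delta(H_0)]=O(\log^2(1/\delta))$.
\item (Worst Case Bounds) The bounds of Theorem \ref{thm:det} hold for every outcome of the random choices.
\end{enumerate}
\end{theorem}

\noindent\emph{Key Ideas.} The proof is in Section \ref{sec:main}. The difficulty is that, without a bound on $\kappa_V$, small pivots need not indicate a nearby eigenvalue. This can be seen on the weighted cyclic shifts considered in \cite{BGS1}. Let the nonzero entries of $W$ be $W(j+1,j)=\beta_j$ and $W(1,n)=\beta_n$. Fix $m<n/2$, set $\beta_n=\beta_1=\dots=\beta_{m-1}=1/4$, and let the other weights be $1$. The first $m$ steps with shift $0$ all have pivot $1/4$. Yet every eigenvalue has modulus $4^{-m/n}$, which is close to $1$ when $n\gg m$.

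The same example suggests the remedy. For any $s$ with $|s|=1/2$,
\[
e_n^*(W-s)^{-1}=\frac{1}{1-4^ms^n}\sum_{j=0}^{n-1}s^je_n^*W^{-j-1}
\]
is a sum of orthogonal vectors, and the term $j=m-1$ shows that its norm is at least $2^m$. A single step from $W$ with shift $s$ therefore has pivot at most $2^{-m}$. This decouples $W$ once $m\ge\log_2(1/\delta)$.

We prove that this is the only way in which pivots can mislead. If the search is deceived for $m\approx\log(1/\delta)$ steps, then at some moment a constant fraction of the points on the sides of its squares were shifts that would have decoupled the matrix immediately (Lemma \ref{lem:wild}). It is therefore enough to insert a random shift of this kind, which we call a \emph{probe}, once every $m$ steps. The proof is a contour integral argument. We control the resolvent on only most of the contour, which may even pass through eigenvalues. So we arrange that the resolvent enters only through combinations that are \emph{polynomials} of degree $O(m)$, and use the Remez inequality to bound them on the remaining part.

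\begin{corollary}[Real and Complex Schur Form]\label{cor:schur}
Let $X\in\C^{n\times n}$. Hessenberg reduction, followed by $\Rand_{1,\delta/n}$ with deflation, computes a unitary $U$ and an upper triangular $T$ with $\|X-UTU^*\|\le\delta\|X\|$. In expectation it uses $O(n\log^2(n/\delta))$ QR steps and $O(n^3\log^2(n/\delta))$ operations. For real $X$ the same holds in real arithmetic with $\Rand_{2,\delta/n}$, where now $U$ is orthogonal and $T$ is block upper triangular with diagonal blocks of order at most two.
\end{corollary}

\begin{remark}[Combination with Standard Shifts]
Since Theorem \ref{thm:main} puts no condition on the starting matrix, one may run Wilkinson or Francis shifts for any number $t_0$ of steps and switch to $\Rand_{k,\delta}$ only if they have not decoupled the matrix. The combined strategy is still local. It agrees with the standard one whenever the latter succeeds within $t_0$ steps, and it obeys our bounds with $t_0$ added.
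\end{remark}

\subsection{History and Related Work}

We discuss only the work closest to ours; \cite[Section 1.2]{BGS1} gives a fuller history.

\medskip
\noindent\emph{Local Strategies.} Apart from the Hermitian results cited above, global convergence is known for unitary matrices under strategies that use exceptional shifts \cite{EH,WG}. Batterson \cite{batterson} proved convergence of the Francis shift on almost every real normal matrix, with no bound on the time. In the other direction, real Rayleigh quotient iteration can fail on an open set of starting vectors \cite{BS}, and Day \cite{day} found matrices on which library strategies stall despite their exceptional shifts. We know of no published strategy with a convergence guarantee on all complex matrices, or on all real matrices in real arithmetic.

\medskip
\noindent\emph{Bounded Eigenvector Condition Number.} We take two ideas from \cite{BGS1}: repeating a shift about $\log\kappa_V$ times suppresses the effects of nonnormality, and stagnation should be turned into information about where to put an exceptional shift. The use of the last pivot to measure progress goes back at least to \cite{HP}. The closest predecessor of our search is the inverse iteration scheme of \cite{BGS3}. It estimates the distance from a point to the spectrum by a power of the resolvent, and then moves to a better point of a small net. That scheme keeps the matrix fixed while it compares the candidates, and it needs a bound on $\kappa_V$ and a random starting vector. Randomly perturbed shifts appear in the finite precision analysis \cite{BGS2}, where they provide forward stability.

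\medskip
\noindent\emph{Regularizing the Input.} A small Gaussian perturbation makes $\kappa_V$ polynomial in $n/\delta$ with high probability. This underlies the spectral bisection algorithm of \cite{BGKS} and Colbrook's logarithmic precision Schur algorithm \cite{colbrookschur}. Both come with floating point guarantees, which we do not provide. Colbrook \cite{colbrookdet} also constructs a regularizing perturbation deterministically. These results replace the input by a better matrix, and they do not address the behavior of \eqref{eq:iter} on the original one.

\medskip
\noindent\emph{Classical Tools.} Searching for a root by subdividing squares is due to Weyl \cite{weyl}. Our contour argument combines Hermite's integral formula for divided differences, the cancellation of inner edges from Goursat's proof of Cauchy's theorem, and the Remez inequality \cite{remez,BE}.

\section{Preliminaries and Notation}\label{sec:prelim}

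Norms are Euclidean or operator norms, and $A-z$ stands for $A-zI$. For diagonalizable $A$, the number $\kappa_V(A)$ is the minimum of $\|V\|\|V^{-1}\|$ over all diagonalizations $A=VDV^{-1}$. All of our shift polynomials have the form
\[
\pi_c(z):=\begin{cases}z-c,&k=1,\\ (z-c)(z-\bar c),&k=2,\end{cases}\qquad c\in\C.
\]

\noindent\emph{Normalization.} If $H_0$ is not already $\delta$-decoupled, then $b=|H_0(n,n-1)|$ satisfies $\delta\|H_0\|<b\le\|H_0\|$. Hence $A:=(\delta/b)H_0$ satisfies
\[
\delta\le\|A\|\le1 .
\]
A strategy for $A$ becomes one for $H_0$ when its shifts are multiplied by $b/\delta$, and this preserves locality. We therefore assume that $H_0=A$. We write ``decoupled'' for ``$\delta$-decoupled'', stop the iteration at the first decoupled iterate, and set
\[
\eta:=\delta^{2k}.
\]
If $p$ is monic of degree $k$, the $(n,n-k)$ entry of $p(H_t)$ is the product of the last $k$ subdiagonal entries of $H_t$. Before decoupling, each of these exceeds $\delta^2$ in modulus. Thus
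\begin{equation}\label{eq:lower}
\|e_n^*p(H_t)\|>\eta\qquad\text{for all monic $p$ of degree $k$, unless $H_t$ is decoupled.}
\end{equation}

\noindent\emph{Pivots and Inverse Iteration.} The \emph{pivot} of step $t$ is $\tau_t:=|R_t(n,n)|$. The following lemma is the standard relation between QR and inverse iteration.

\begin{lemma}[Pivots]\label{lem:pivot}
Suppose that none of $H_0,\dots,H_t$ is decoupled.
\begin{enumerate}
\item[(a)] We have $\tau_t=\|e_n^*p_t(H_{t+1})\|$, so $\tau_t$ can be computed from the last $k$ rows of $H_{t+1}$ in $O(1)$ operations. If $\tau_t\le\eta$, then $H_{t+1}$ is decoupled.
\item[(b)] If $p_t(A)$ is singular, then $\tau_t=0$.
\item[(c)] The row vector
\[
x_t:=e_n^*\,p_0(A)^{-1}\cdots p_{t-1}(A)^{-1}
\]
is well defined, and $\|x_tp(A)\|>\eta\|x_t\|$ for every monic $p$ of degree $k$. If $p_t(A)$ is invertible, then $\|x_{t+1}\|=\|x_t\|/\tau_t$.
\end{enumerate}
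\end{lemma}

\begin{proof}
(a) We have $p_t(H_{t+1})=R_tQ_t$, whose last row has norm $\tau_t$. Now use \eqref{eq:lower}.

(b) The kernel of $p_t(H_t)$ is nonzero and invariant under $H_t$, so it contains an eigenvector $y$. The subdiagonal entries of $H_t$ are nonzero, so $y_n=0$ would force $y=0$. The last coordinate of $R_ty=0$ then gives $\tau_t=0$.

(c) By (a) and (b), $p_i(A)$ is invertible for $i<t$. Whenever $p_i(A)$ is invertible,
\[
e_n^*p_i(H_i)^{-1}=R_i(n,n)^{-1}e_n^*Q_i^* .
\]
Let $U_i=Q_0\cdots Q_{i-1}$, so that $H_i=U_i^*AU_i$. By induction,
\[
x_t=\Big(\prod_{i<t}R_i(n,n)\Big)^{-1}e_n^*U_t^*,
\]
and the same holds for $x_{t+1}$ if $p_t(A)$ is invertible. This gives the formula for $\|x_{t+1}\|$. It also gives $\|x_tp(A)\|=\|x_t\|\,\|e_n^*p(H_t)\|$, to which \eqref{eq:lower} applies.
\end{proof}

We call $x_t$ the \emph{state} at time $t$. States occur only in the analysis and are never computed.

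\medskip
\noindent\emph{Covers.} Let $\rho>0$ and $c\in\C$, with $\Im c\ge0$ if $k=2$. We define a \emph{cover} $\Cov(c,\rho)$ of the set $\{|\pi_c|\le\rho\}$. All squares below are closed and have sides parallel to the axes.
\begin{itemize}
\item If $k=1$, put $r=\rho$ and let $S$ be the square of side $2r$ centered at $c$. Cut $S$ into $J=4$ equal squares $S_1,\dots,S_J$, and put $\Omega_j=S_j$.
\item If $k=2$, put $y=\Im c$ and $r=\rho/\max\{\sqrt\rho,y\}$. Let $S$ be the square of side $2r$ centered at $\Re c+i\max\{y,r\}$; it lies in the closed upper half plane. Cut $S$ into $J=64$ equal squares $S_1,\dots,S_J$, and let $\Omega_j$ be the union of $S_j$ and its mirror image in the real axis.
\end{itemize}
In both cases $c_j$ denotes the center of $S_j$, and $\Omega=\bigcup_j\Omega_j$. The \emph{tiles} of the cover are the $S_j$ together with, if $k=2$, their mirror images. Its \emph{edges} are the sides of the tiles, and there are at most $512$ of them. Each edge either lies in $\partial\Omega$ and belongs to one tile, or is shared by exactly two tiles.

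\begin{lemma}[Geometry of a Cover]\label{lem:cover}
The cover $\Cov(c,\rho)$ has the following properties.
\begin{enumerate}
\item[(a)] We have $c\in S$ and $\{|\pi_c|\le\rho\}\subset\Omega$. In particular, the zeros of $\pi_c$ are interior to $\Omega$, and $|\pi_c|\ge\rho$ on $\partial\Omega$.
\item[(b)] $|\pi_{c_j}|\le\rho/\sqrt2$ on $\Omega_j$.
\item[(c)] $|\pi_w(z)|\le17\rho$ for all $z,w\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=1$ all three claims are immediate. Let $k=2$. By symmetry it suffices to consider points in the closed upper half plane. Let $Y=\max\{y,r\}+r$ be the height of the top side of $S$. Since $r^2\le\rho$ and $ry\le\rho$, we have $rY\le2\rho$.

If $\Im z\ge0$, then $|z-\bar c|\ge\max\{|z-c|,y\}$. So $|\pi_c(z)|\le\rho$ implies $|z-c|\le r$, and hence $z\in S$. This proves (a).

The square $S_j$ has side $h=r/4$. For $z\in S_j$ we have $|z-c_j|\le h/\sqrt2$ and
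\[
|z-\bar c_j|\le h/2+Y+(Y-h/2)=2Y .
\]
The product of these bounds is at most $\rho/\sqrt2$, which proves (b). Finally, for $z,w\in S$,
\[
|z-w|\,|z-\bar w|\le2\sqrt2\,r\,(2r+2Y)\le12\sqrt2\,\rho<17\rho .\qedhere
\]
\end{proof}

Set $\theta:=0.9$. Every cover we use is obtained from $\Cov(0,4)$ by repeatedly passing from $\Cov(c,\rho)$ to one of the covers $\Cov(c_j,\theta\rho)$. After $i$ such passages, $\operatorname{diam}S\le3r\le12\theta^{i/2}$. These diameters sum to less than $250$, so all of our covers lie in the disk $|z|\le250$. With $C_0:=500^2$ we therefore have
\begin{equation}\label{eq:C0}
|\pi_s(z)|\le C_0\quad\text{and}\quad\|A-z\|\le C_0
\end{equation}
whenever $s$ and $z$ belong to any two of these covers. Moreover, the edges of each such cover have total length at most $256$.

\section{Well-Conditioned Matrices}\label{sec:warm}

Both strategies are built from the routine below, which generates shifts for the ongoing iteration. Every step it takes is kept. In particular, when it gives up, the next call continues from the current iterate. Probes are not needed for Theorem \ref{thm:det}, but we allow them in the first two lemmas so that these can be reused in Section \ref{sec:main}.

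\medskip
\noindent
\begin{boxedminipage}{\textwidth}
\[\Search(m)\]
\textbf{Input:} an integer $m\ge1$, and whether probes are on or off\\
\textbf{Ensures:} within $O(m\log(1/\delta))$ steps, the iterate decouples or the routine gives up
\begin{enumerate}
\item $(c,\rho)\leftarrow(0,4)$.
\item Let $c_1,\dots,c_J$ be the centers of $\Cov(c,\rho)$. For $j=1,\dots,J$, repeat the following $31^j$ times:
\begin{enumerate}
\item If probes are on, choose a uniformly random edge among the edges of $\Cov(c,\rho)$ and of $\Cov(c_j,\theta\rho)$, and a uniformly random point $s$ on it. Take one QR step with $\pi_s$.
\item Take $m$ QR steps with $\pi_{c_j}$.
\item If the product of the pivots in (a) and (b) is at most $(\theta^2\rho)^m$, set $(c,\rho)\leftarrow(c_j,\theta\rho)$ and start line 2 afresh.
\end{enumerate}
\item Give up.
\end{enumerate}
\end{boxedminipage}
\medskip

One execution of (a)--(c) is a \emph{round at $c_j$}. The round \emph{succeeds} if the test in (c) is passed, and \emph{fails} otherwise. The rounds performed with one value of $(c,\rho)$ form a \emph{level}, which contains at most
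\[
N:=\sum_{j=1}^J31^j
\]
rounds. The routine stores $c$, $\rho$, a few counters and two running products, so it is local by Lemma \ref{lem:pivot}(a).

\begin{lemma}[Length of a Search]\label{lem:length}
Every level that $\Search(m)$ enters before decoupling has $\rho>\eta^2$. Consequently, the iterate decouples or the routine gives up within $O(m\log(1/\delta))$ steps.
\end{lemma}

\begin{proof}
A level $(c,\rho)$ other than the first is entered after a round whose pivots have product at most $(\theta\rho)^m$. There are at most $m+1\le2m$ of these pivots, and each exceeds $\eta$ if the iterate has not decoupled. Thus $\rho>\eta^2$. Since $\rho$ shrinks by the factor $\theta$ from each level to the next, there are $O(\log(1/\delta))$ levels. Each has at most $(m+1)N$ steps.
\end{proof}

It remains to understand when the routine gives up. We say that it does so only if it reaches line 3 with no iterate decoupled. The next lemma records what the pivots tell us in that event.

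\begin{lemma}[Consequences of Giving Up]\label{lem:record}
Suppose that $\Search(m)$ gives up at the level $(c,\rho)$, and that $m\ge500$ if probes are on. Let $v$ be the state at the start of this level, and let $v_j$ be the state at the start of its last round at $c_j$. Write $v=v_jP_j(A)$, where $P_j$ is the product of the shift polynomials applied in between.
\begin{enumerate}
\item[(a)] For $j=1,\dots,J$,
\[
\|v_j\|\max_{\Omega_j}|P_j|\le\theta^{30m}\|v\| .
\]
\item[(b)] Let $\sigma=\pi_s$ if the level was entered through a successful round with probe $s$, and let $\sigma=1$ otherwise. Then $u:=v\,\sigma(A)\pi_c(A)^m$ satisfies
\[
\|u\|\le(\theta\rho)^m\|v\| .
\]
Unless the level is the first, $u$ is the state at the start of the successful round that preceded it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $z\in\Omega_j$, and follow the product of the norm of the state and the modulus at $z$ of the accumulated shift polynomial. By Lemma \ref{lem:pivot}(c), a failed round multiplies the norm of the state by less than $(\theta^2\rho)^{-m}$. Its probe, if there is one, contributes a factor $|\pi_s(z)|\le C_0\le1.03^m$ to the polynomial. By Lemma \ref{lem:cover}, the product is therefore multiplied by at most
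\begin{align*}
\Big(\frac{1.03}{\sqrt2\,\theta^2}\Big)^m&\le\theta^m&&\text{in a round at $c_j$},\\
\Big(\frac{1.03\cdot17}{\theta^2}\Big)^m&\le\theta^{-30m}&&\text{in a round at $c_i$ with $i<j$}.
\end{align*}
Between $v$ and $v_j$ there are $31^j-1$ rounds of the first kind and $\sum_{1\le i<j}31^i=(31^j-31)/30$ rounds of the second. The total factor is at most $\theta^{30m}$.

(b) At the first level, $\|u\|=\|vA^{km}\|\le\|v\|$ and $\theta\rho>1$. At a later level, the preceding round applied the polynomial $\sigma\pi_c^m$, so it started from $u$. The product of its pivots equals $\|u\|/\|v\|$. Since that round succeeded with parameter $\rho/\theta$, this product is at most $(\theta\rho)^m$.
\end{proof}

Informally, (b) says that $v$ has little spectral mass outside $\Omega$, while (a) says that it has little spectral mass in each $\Omega_j$. For a well-conditioned matrix this is a contradiction.

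\begin{lemma}[No Stagnation, Well-Conditioned Case]\label{lem:warm}
Suppose that $A$ is diagonalizable and $65\,\kappa_V(A)\,\theta^m<1$. Then $\Search(m)$ without probes never gives up, at whatever time it is called.
\end{lemma}

\begin{proof}
Write $A=VDV^{-1}$ with $D=\operatorname{diag}(\lambda_i)$, $\|V^{-1}\|=1$ and $\|V\|=\kappa:=\kappa_V(A)$. For a row vector $x$ and a set $F\subset\C$, put
\[
|x|_F=\Big(\sum_{i:\,\lambda_i\in F}|(xV)_i|^2\Big)^{1/2}.
\]
Then $\|x\|\le|x|_\C\le\kappa\|x\|$, and $xp(A)V=xVp(D)$ for every polynomial $p$. If the routine gives up, then in the notation of Lemma \ref{lem:record},
\begin{align*}
|v|_{\C\setminus\Omega}&\le\rho^{-m}|u|_\C\le\kappa\,\theta^m\|v\|&&\text{by Lemmas \ref{lem:cover}(a) and \ref{lem:record}(b)},\\
|v|_{\Omega_j}&\le|v_j|_\C\max_{\Omega_j}|P_j|\le\kappa\,\theta^m\|v\|&&\text{by Lemma \ref{lem:record}(a)}.
\end{align*}
Adding these gives $\|v\|\le(J+1)\kappa\theta^m\|v\|<\|v\|$, which is impossible.
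\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}, bound \eqref{eq:detkappa}]
Let $\Det_{k,\delta}$ run $\Search(2^i)$ without probes for $i=0,1,2,\ldots$ in succession. By Lemmas \ref{lem:length} and \ref{lem:warm}, the iterate decouples at the latest during a search with $2^i=O(\log(2\kappa_V(A)))$. The searches up to and including that one take $O(2^i\log(1/\delta))$ steps in total.
\end{proof}

\section{Arbitrary Matrices}\label{sec:main}

Lemmas \ref{lem:length} and \ref{lem:record} hold for every matrix. Eigenvectors entered only in Lemma \ref{lem:warm}, where they allowed us to split $v$ according to the location of the eigenvalues. In this section we reach the same contradiction from a weaker hypothesis, one that a probe is able to test. Section \ref{sec:strategy} states this as a lemma and deduces our theorems from it. The lemma is proved in Sections \ref{sec:calculus} and \ref{sec:wild}.

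\medskip
\noindent\emph{Notation and Constants.} For a row vector $x$ we write
\[
f_x(z):=x(A-z)^{-1}.
\]
The parameters used below are collected here.
\begin{center}
\begin{tabular}{l|l|l}
\textbf{Symbol}&\textbf{Meaning}&\textbf{Value}\\\hline
$\eta$&Pivot size that forces decoupling&$\delta^{2k}$\\
$\theta$&Contraction per level&$0.9$\\
$J$&Number of centers in a cover&$4$ if $k=1$; $64$ if $k=2$\\
$N$&Maximum number of rounds per level&$\sum_{j=1}^J31^j$\\
$C_0$&Constant in \eqref{eq:C0}&$500^2$\\
$\eps$&Exceptional fraction of an edge&$(400N)^{-2}$\\
$m_\delta$&Value of $m$ when probes are on&$500+\lceil160\log(1/\delta)\rceil$
\end{tabular}
\end{center}

\begin{definition}[Tame Vectors]
A row vector $x$ is \emph{$B$-tame} on a segment $e\subset\C$ if, for all $z\in e$ outside a set of length at most $\eps|e|$, the matrix $A-z$ is invertible and
\[
\|f_x(z)\|\le B\|x\| .
\]
\end{definition}

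Nothing is assumed on the exceptional set, which may contain any number of eigenvalues. Nothing is assumed about the operator norm of the resolvent either.

\subsection{The Shifting Strategy}\label{sec:strategy}

The strategy interleaves the searches of $\Det_{k,\delta}$ with a comparable amount of work on searches that use probes.

\medskip
\noindent
\begin{boxedminipage}{\textwidth}
\[\Rand_{k,\delta}\]
\textbf{Input:} Hessenberg $H_0$, normalized as in Section \ref{sec:prelim}\\
\textbf{Output:} a $\delta$-decoupled iterate

\smallskip
For $i=0,1,2,\ldots$, until the iterate decouples, perform \emph{phase $i$}:
\begin{enumerate}
\item Run $\Search(2^i)$ with probes off.
\item Run $\Search(m_\delta)$ with probes on, $\lfloor2^i/m_\delta\rfloor$ times in succession.
\end{enumerate}
\end{boxedminipage}
\medskip

The following lemma takes the place of Lemma \ref{lem:warm}.

\begin{lemma}[Stagnation Implies a Large Resolvent]\label{lem:wild}
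Let $m\ge500$ and $B\ge1$ satisfy
\begin{equation}\label{eq:mB}
123\,B<\eta\,e^{m/20}.
\end{equation}
Suppose that $\Search(m)$, with or without probes, gives up at the level $(c,\rho)$. Then some round started from a state that is not $B$-tame on some edge of $\Cov(c,\rho)$. This round either belongs to the level $(c,\rho)$ or is the successful round that preceded it.
\end{lemma}

The two possibilities in the last sentence are the reason that a probe is drawn from the edges of two covers.

\begin{lemma}[Guarantees for Probes]\label{lem:probe}
Conditionally on everything that precedes it, a call to $\Search(m_\delta)$ with probes decouples the iterate with probability at least $\gamma:=\eps/1024$.
\end{lemma}

\begin{proof}
Put $B=C_0/\eta$. Since $\eta^2\ge\delta^8$ and $123\,C_0<e^{25}$, condition \eqref{eq:mB} holds for $m=m_\delta$. Call a round \emph{wild} if its starting state is not $B$-tame on one of the edges from which its probe is to be drawn. Whether a round is wild is determined before its probe is drawn. Let $\mathcal W$ be the event that a wild round begins during the call.

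On the complement of $\mathcal W$ the routine cannot give up, by Lemma \ref{lem:wild}. It therefore decouples the iterate, by Lemma \ref{lem:length}.

On $\mathcal W$, condition on the history up to the time $t$ at which the first wild round begins. The probe $s$ is drawn from at most $1024$ edges. With probability at least $\gamma$, then, either $s$ is an eigenvalue of $A$ or $\|f_{x_t}(s)\|>B\|x_t\|$. In the first case $\tau_t=0$, by Lemma \ref{lem:pivot}(b). In the second case $\pi_s(A)$ is invertible, since $A$ is real when $k=2$. Moreover $f_{x_t}(s)$ equals $x_{t+1}$ if $k=1$, and equals $x_{t+1}(A-\bar s)$ if $k=2$. By \eqref{eq:C0},
\[
\frac{\|x_t\|}{\tau_t}=\|x_{t+1}\|\ge\frac{\|f_{x_t}(s)\|}{C_0}>\frac{\|x_t\|}{\eta}.
\]
So $\tau_t<\eta$ in both cases, and $H_{t+1}$ is decoupled.

Altogether the call decouples the iterate with probability at least $1-\P[\mathcal W]+\gamma\,\P[\mathcal W]\ge\gamma$.
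\end{proof}

Only the first wild round is used in this proof. There is no union bound over rounds, which is why $\gamma$ does not depend on $\delta$.

\begin{proof}[Proof of Theorem \ref{thm:det}, bound \eqref{eq:detn}]
Consider any level that is entered before decoupling. It has $\rho>\eta^2$, by Lemma \ref{lem:length}, and $r\ge\rho/250$. Each edge $e$ of its cover therefore has length at least $\eta^2/1000$. Put $d=\eps\eta^2/(2000n)$. The points of $e$ within distance $d$ of an eigenvalue form a set of length at most $2dn\le\eps|e|$. At all other points of $e$,
\[
\|(A-z)^{-1}\|\le\frac{\|A-z\|^{n-1}}{|\det(A-z)|}\le(C_0/d)^n=:B .
\]
So every vector is $B$-tame on every such edge, and $\log(B/\eta)=O(n\log(n/\delta))$. By Lemma \ref{lem:wild}, $\Search(2^i)$ cannot give up once $2^i$ exceeds a constant multiple of $n\log(n/\delta)$. Summing the bound of Lemma \ref{lem:length} over the searches up to that one proves \eqref{eq:detn}.
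\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:length}, phases $0,\dots,i$ take $O(2^i\log(1/\delta))$ steps in total.

\emph{Rapid decoupling.} Let $i$ be the least integer with $2^i\ge m_\delta\lceil\ell/\gamma\rceil$, so that $2^i=O(\ell\log(1/\delta))$. Phase $i$ calls for at least $\ell/\gamma$ searches with probes. By Lemma \ref{lem:probe}, the probability that the phase ends without decoupling is at most $(1-\gamma)^{\ell/\gamma}\le e^{-\ell}$.

\emph{Worst case bounds.} The two parts of the proof of Theorem \ref{thm:det} show that $\Search(2^i)$ without probes cannot give up once $2^i$ is large enough, regardless of which shifts were applied earlier. They therefore apply to line 1 of each phase.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schur}]
Hessenberg reduction takes $O(n^3)$ operations. As long as some diagonal block has order greater than $k$, run $\Rand_{k,\delta/n}$ on it, apply the similarities to the whole matrix, and set the resulting small subdiagonal entry to zero. There are at most $n-1$ such deflations. Each block is a principal submatrix of a unitary conjugate of its parent, so its norm is at most $\|X\|$. Each deflation thus changes the matrix by at most $(\delta/n)\|X\|$. By Theorem \ref{thm:main} it is reached in $O(\log^2(n/\delta))$ expected steps, and a step costs $O(n^2)$ operations including the update of $U$.
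\end{proof}

\subsection{An Approximate Functional Calculus without Eigenvectors}\label{sec:calculus}

We use the Remez inequality in the following form \cite{remez}, \cite[Theorem 5.1.1]{BE}. Let $0<\alpha<1$, and let $p$ be a real polynomial of degree at most $M$ with $|p|\le1$ on a subset of $[-1,1]$ of length at least $2(1-\alpha)$. Then
\begin{equation}\label{eq:remez}
\max_{[-1,1]}|p|\le T_M\Big(\frac{1+\alpha}{1-\alpha}\Big),
\end{equation}
where $T_M$ is the Chebyshev polynomial of degree $M$.

\begin{lemma}[Remez Inequality for Vectors]\label{lem:remez}
Let $g$ be a polynomial of degree at most $M$ whose coefficients are row vectors, and let $e\subset\C$ be a segment. If $\|g\|\le a$ on $e$ outside a set of length at most $2\eps|e|$, then $\|g\|\le a\exp(5M\sqrt\eps)$ on all of $e$.
\end{lemma}

\begin{proof}
Let $\zeta:[-1,1]\to e$ be an affine parametrization. For each unit column vector $\xi$, apply \eqref{eq:remez} with $\alpha=2\eps$ to the real polynomial $x\mapsto\Re\big(g(\zeta(x))\xi\big)$. Since $T_M(x)\le(x+\sqrt{x^2-1})^M$ for $x\ge1$, and $\alpha\le1/4$, the factor lost is at most
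\[
\Big(\frac{1+\sqrt\alpha}{1-\sqrt\alpha}\Big)^M\le\exp(3M\sqrt\alpha)\le\exp(5M\sqrt\eps).\qedhere
\]
\end{proof}

The next proposition is the inequality behind Lemma \ref{lem:warm}, with $\kappa_V$ replaced by the tameness constant $B$ times a factor that grows very slowly with the degree. Recall that $\Cov(c,\rho)$ is one of the covers descended from $\Cov(0,4)$.

\begin{proposition}[Approximate Functional Calculus]\label{prop:calc}
Let $\Omega=\bigcup_j\Omega_j$ be the region of $\Cov(c,\rho)$. Let $q_0$ be a nonconstant monic polynomial whose zeros are all interior to $\Omega$, and suppose that $0<a\le|q_0|\le\Gamma a$ on $\partial\Omega$. Let $q_1,\dots,q_J$ be polynomials with $\deg q_0+\deg q_j\le M$. Suppose that the row vectors $u,w,v_1,\dots,v_J$ satisfy
\[
u=w\,q_0(A)\qquad\text{and}\qquad w=v_j\,q_j(A)\quad(j=1,\dots,J).
\]
If $u$ is $B$-tame on each edge in $\partial\Omega$, and each $v_j$ is $B$-tame on each edge of the cover, then
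\[
\|w\|\le41\,B\exp(5M\sqrt\eps)\Big(\frac{\|u\|}{a}+2\Gamma K\Big),\qquad\text{where }K:=\max_j\Big(\|v_j\|\max_{\Omega_j}|q_j|\Big).
\]
\end{proposition}

\begin{proof}
\emph{An exact formula for $w$.} For a polynomial $q$, the expression $(q(A)-q(z))(A-z)^{-1}$ is a polynomial in $z$ of degree less than $\deg q$. If $q$ is monic and nonconstant, its coefficient of $z^{\deg q-1}$ is the identity. Hence
\begin{align*}
g_0(z)&:=w\,(q_0(A)-q_0(z))(A-z)^{-1}=f_u(z)-q_0(z)f_w(z),\\
g_j(z)&:=v_j(q_j(A)-q_j(z))(A-z)^{-1}=f_w(z)-q_j(z)f_{v_j}(z)\qquad(j=1,\dots,J)
\end{align*}
are polynomials, defined on all of $\C$. The expressions on the right are valid off the spectrum of $A$.

The rational function $g_0/q_0$ has all of its poles inside $\Omega$, and it equals $w/z+O(|z|^{-2})$ at infinity. By the residue theorem,
\[
\oint_{\partial\Omega}\frac{g_0}{q_0}\,dz=2\pi i\,w .
\]
For each $j$ and each tile of $\Omega_j$, add the integral of $g_j$ around the positively oriented boundary of that tile. These integrals vanish because $g_j$ is a polynomial. Collecting terms edge by edge gives
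\begin{equation}\label{eq:glue}
2\pi i\,w=\sum_{e\subset\partial\Omega}\int_e\frac{g_0+q_0\,g_{j(e)}}{q_0}\,dz+\sum_{e\text{ shared}}\int_e\big(g_{j(e)}-g_{j'(e)}\big)\,dz .
\end{equation}
Here $j(e)$ is the index of the tile to the left of the oriented edge $e$, and $j'(e)$ is the index of the tile to its right.

\emph{Shared edges.} Write $j=j(e)$ and $j'=j'(e)$. The term $f_w$, about which we know nothing, cancels:
\[
g_j-g_{j'}=q_{j'}f_{v_{j'}}-q_jf_{v_j}.
\]
Since $e\subset\Omega_j\cap\Omega_{j'}$, tameness bounds the norm of the right side by $2BK$ outside a subset of $e$ of length at most $2\eps|e|$. The left side is a polynomial of degree at most $M$. By Lemma \ref{lem:remez}, the integrand has norm at most $2BK\exp(5M\sqrt\eps)$ on all of $e$.

\emph{Boundary edges.} Again $f_w$ cancels:
\[
g_0+q_0g_j=f_u-q_0q_jf_{v_j}.
\]
The right side has norm at most $B(\|u\|+\Gamma aK)$ outside a subset of $e$ of length at most $2\eps|e|$. The left side is a polynomial of degree at most $M$. We apply Lemma \ref{lem:remez} and then divide by $|q_0|\ge a$. This shows that the integrand has norm at most $B(\|u\|/a+\Gamma K)\exp(5M\sqrt\eps)$ on all of $e$.

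Insert both bounds in \eqref{eq:glue}. The claim follows because $\Gamma\ge1$ and the edges have total length at most $256<41\cdot2\pi$.
\end{proof}

\subsection{Analysis of a Failed Search}\label{sec:wild}

\begin{proof}[Proof of Lemma \ref{lem:wild}]
Suppose, to the contrary, that all of the rounds named in the lemma start from states that are $B$-tame on every edge of $\Cov(c,\rho)$. Take $v$, $v_j$, $P_j$, $\sigma$ and $u$ from Lemma \ref{lem:record}, and set
\[
w=v\,\sigma(A),\qquad q_0=\pi_c^m,\qquad q_j=\sigma P_j .
\]
Then $u=wq_0(A)$ and $w=v_jq_j(A)$. In effect we have used commutativity to move the probe of the preceding round to the end of that round, so that $q_0$ has no zeros other than those of $\pi_c$. By Lemma \ref{lem:pivot}(c), or trivially if $\sigma=1$,
\[
\|w\|\ge\eta\|v\| .
\]

We check the hypotheses of Proposition \ref{prop:calc}. Each $v_j$ is tame by assumption. So is $u$, unless the level is the first. At the first level, Lemma \ref{lem:cover}(a) gives $|z|^k\ge4$ on $\partial\Omega$. Hence $\|(A-z)^{-1}\|\le1\le B$ there, and $u$ is tame on the edges in $\partial\Omega$ in this case too.

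By Lemma \ref{lem:cover} we may take $a=\rho^m$ and $\Gamma=17^m\le\theta^{-27m}$. The polynomial $P_j$ accounts for at most $N-1$ rounds, so
\[
\deg q_0+\deg q_j\le k(m+1)N\le4mN=:M .
\]
By the choice of $\eps$, we have $\exp(5M\sqrt\eps)=e^{m/20}$. On $\Omega$ we have $|\sigma|\le C_0\le\theta^{-m}$, so Lemma \ref{lem:record} gives
\[
\frac{\|u\|}{a}\le\theta^m\|v\|\qquad\text{and}\qquad\Gamma K\le\theta^{-27m}\,\theta^{-m}\,\theta^{30m}\|v\|\le\theta^m\|v\| .
\]
Therefore
\begin{align*}
\eta\|v\|\le\|w\|&\le123\,B\,e^{m/20}\,\theta^m\|v\|&&\text{Proposition \ref{prop:calc}}\\
&\le123\,B\,e^{-m/20}\|v\|&&\text{since }\theta\le e^{-1/10}\\
&<\eta\|v\|&&\text{by \eqref{eq:mB} and }v\ne0,
\end{align*}
a contradiction.
\end{proof}

\begin{remark}[Size of the Constants]\label{rem:constants}
We chose the parameters so that one short argument covers both values of $k$. The number $N$ is about $10^6$ for $k=1$ and about $10^{95}$ for $k=2$, and the constant in Theorem \ref{thm:main} is a large multiple of $N^3$. One factor of $N$ comes from the geometric schedule that compensates for steps spent on wrong squares. The other two come from the value of $\eps$ needed in the Remez inequality. Finding a local strategy with the same guarantee and moderate constants remains open.
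\end{remark}

\end{document}
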